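\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,hyperref}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\g{\mathfrak{g}}
\def\p{\mathfrak{p}}
\def\u{\mathfrak{u}}
\def\n{\mathfrak{n}}
\def\a{\mathfrak{a}}
\def\b{\mathfrak{b}}
\def\m{\mathfrak{m}}
\def\ad{\operatorname{ad}}
\def\Ad{\operatorname{Ad}}
\def\tr{\operatorname{tr}}

\begin{document}

\centerline{{\LARGE\textbf{Poisson structures on Grassmannians}}}
\vspace{0.3cm}
\centerline{{\LARGE\textbf{and the classical Yang--Baxter equation}}}

\vskip1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.} We classify holomorphic Poisson structures on the Grassmannians $Gr(k,n)$ with $3\le k\le n-3$ and, more generally, on all irreducible compact Hermitian symmetric spaces other than projective spaces, quadrics and $Gr(2,n)$. These structures are in bijection with normalized solutions of the classical Yang--Baxter equation with a spectral parameter, so each of them is elliptic, trigonometric or rational. We deduce that Bondal's conjecture on degeneracy loci holds for every Poisson structure on these varieties.

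\tableofcontents

\section{Introduction}

A point of the Grassmannian $Gr(k,n)$ is a complex $k\times n$ matrix $x$ of rank $k$, considered up to the transformations $x\mapsto ax$, $a\in GL_k$. Any holomorphic bivector field on $Gr(k,n)$ can be written as
\begin{equation}\label{br}
\{f,g\}=\sum_{i,j} r^{ij}\,\tr\Big(\frac{\partial f}{\partial x}\,x\,e_i\Big)\tr\Big(\frac{\partial g}{\partial x}\,x\,e_j\Big).
\end{equation}
Here $e_i$ is a basis of $sl_n$, the tensor $r=\sum r^{ij}e_i\otimes e_j$ is skew-symmetric, and the $n\times k$ matrix $\partial f/\partial x$ is defined by $df=\tr(\frac{\partial f}{\partial x}dx)$.

For which $r$ is (\ref{br}) a Poisson structure? Constant solutions of the classical Yang--Baxter equation have this property, and so do solutions of its modified version \cite{KRR}. Further examples come from vector bundles on elliptic curves \cite{FO,Pol2}.

This question is a case of the classification problem for Poisson structures on Fano manifolds of Picard number one. The problem was solved in dimension three in \cite{CL,LPT}; see the survey \cite{Pym}. As far as we know, it has not been solved for any such manifold of dimension at least four that carries nonzero Poisson structures.

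Our starting point is an idea of Odesskii and Sokolov \cite{OS}. They consider noncommuting coordinates $x_1,\dots,x_n$ modulo $x_i\mapsto ax_i$ and point out that the Jacobi identity for a quadratic bracket is needed only modulo the Euler identities satisfied by invariant functions. For their elliptic brackets they find auxiliary constants that express the Jacobiator through these identities. A function on the Grassmannian obeys an identity of the same kind:
\begin{equation}\label{eul}
x\,\frac{\partial f}{\partial x}=0 .
\end{equation}

We run this argument in the opposite direction. We show that such auxiliary constants exist for every Poisson structure, and we read them as the coefficient $r_1$ of a series
$$r(u)=\frac{\Omega}{u}+r_0+r_1u+\cdots,$$
where $r_0$ is the tensor in (\ref{br}) and $\Omega$ is the Casimir tensor. The Jacobi identity modulo (\ref{eul}) becomes the lowest order part of the classical Yang--Baxter equation for $r(u)$. All higher order parts can then be solved, and the series converges.

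The argument works for the following homogeneous spaces $X=G/P$:
\begin{equation}\label{list}
\begin{array}{c}
Gr(k,n),\ \ 3\le k\le n-3;\qquad LG(n,2n),\ \ n\ge3;\\[2mm]
OG(n,2n),\ \ n\ge5;\qquad E_6/P_1;\qquad E_7/P_7 .
\end{array}
\end{equation}
Here $LG$ is the Lagrangian Grassmannian and $OG$ is the spinor variety. In Section 3 we prove that the Poisson structures on $X$ correspond bijectively to normalized $r$-matrices for the Lie algebra of $G$. The theorem of Belavin and Drinfeld \cite{BD1} then divides them into three types. For $Gr(k,n)$ the answer does not depend on $k$.

How large are the loci where a Poisson structure drops rank? Bondal \cite{Bon} conjectured that on a Fano manifold $X$ the locus of rank at most $2l$ has a component of dimension at least $2l+1$ whenever $2l<\dim X$. This was proved in dimension three by Polishchuk \cite{Pol1}, in dimension four by Gualtieri and Pym \cite{GP}, and in dimension five by Druel, Pereira, Pym and Touzet \cite{DPPT}; see also \cite{Aza}. In Section 4 we prove the conjecture for all $l$ and all Poisson structures on the varieties (\ref{list}), whose dimensions are unbounded. We do not prove it for arbitrary Fano manifolds. Our classification does not cover projective spaces, quadrics or $Gr(2,n)\cong Gr(n-2,n)$.

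\section{Bivector fields on Hermitian symmetric spaces}

\subsection{Recollection of polyvector fields}

Let $G$ be a simply connected complex simple group with Lie algebra $\g$. We identify $\g$ with $\g^*$ by the Killing form $(\,,)$. Let $e_i$ be an orthonormal basis and $\Omega=\sum e_i\otimes e_i$, so that $\sum[e_i,[e_i,b]]=b$ for all $b\in\g$.

Let $X=G/P$, where $P$ is a parabolic subgroup whose nilradical $\u$ is abelian and nonzero. We fix a Borel subalgebra $\b$ in the Lie algebra of $P$. For $x\in X$ we denote by $\p_x$ the stabilizer of $x$ in $\g$ and by $\u_x=\p_x^{\perp}$ its nilradical. Then
$$T_xX=\g/\p_x,\qquad T^*_xX=\u_x .$$
Thus the differential of a function $f$ at $x$ is an element $\nabla f\in\u_x$, and any two functions satisfy
\begin{equation}\label{eul2}
[\nabla f,\nabla g]=0 .
\end{equation}
For the Grassmannian, $\nabla f$ is a constant multiple of $\frac{\partial f}{\partial x}x$, and (\ref{eul2}) follows from (\ref{eul}). We call (\ref{eul2}) the Euler identity.

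A tensor $r\in\Lambda^j\g$ defines the polyvector field
$$\pi_r(f_1,\dots,f_j)=r(\nabla f_1,\dots,\nabla f_j).$$
The map $r\mapsto\pi_r$ respects Schouten brackets, up to a conventional sign. In particular, for $r\in\Lambda^2\g$ the field $\pi_r$ is Poisson if and only if $\pi_{[r,r]}=0$.

The next statement combines the Borel--Weil theorem with Kostant's decomposition of $\Lambda^j\u$ \cite{Kos1}.

{\bf Lemma 1.} The map $\Lambda^j\g\to H^0(X,\Lambda^jT_X)$ is surjective. Its target is dual to $\bigoplus_{\m}V_{\m}$. Here $\m$ runs over the $j$-dimensional $\b$-stable subspaces of $\u$, and $V_{\m}$ is the irreducible $\g$-module whose highest weight is the sum of the roots of $\m$.

Let $\theta$ be the highest root, $\delta$ the primitive imaginary affine root, and $\alpha_0=\delta-\theta$. We use two properties of the spaces (\ref{list}). First, the dual Coxeter number satisfies $h^\vee\ge4$. Second, in the extended Dynkin diagram the simple root $\alpha_P$ that defines $P$ is at distance at least $3$ from $\alpha_0$. In the five cases this distance is $\min(k,n-k)$, $n$, $n-2$, $4$ and $6$.

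{\bf Lemma 2.} Let $X$ be one of the spaces (\ref{list}). Let $I$ be a set of at most three positive roots which contains, together with any root, all larger roots. Then all roots in $I$ are roots of $\u$.

{\bf Proof.} A root $\alpha\in I$ is obtained from $\theta$ by subtracting at most two simple roots. The affine root $\delta-\alpha$ therefore has height at most $3$. Its support is connected and contains $\alpha_0$, so it does not contain $\alpha_P$. Hence $\alpha_P$ occurs in $\alpha$ with the same coefficient as in $\theta$, namely $1$. $\square$

\subsection{The Jacobi identity modulo the Euler identity}

On $\g((z))$ consider the invariant form $\langle a,b\rangle=\operatorname{Res}_{z=0}(a,b)\,dz$. The subalgebras $\g[[z]]$ and $\n=z^{-1}\g[z^{-1}]$ are isotropic and complementary. Let $C^j$ be the space of alternating $j$-forms on $\n$. By means of $\langle\,,\rangle$ we identify it with the space of skew-symmetric elements of $\g^{\otimes j}[[z_1,\dots,z_j]]$.

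The space $\bigoplus C^j$ carries the Chevalley--Eilenberg differential $d$ of $\n$ and the Schouten bracket of $\g[[z]]$. Since $(\g((z)),\g[[z]],\n)$ is a Manin triple, these operations make it a differential graded Lie algebra, with the degree shifted by one \cite{Dr}.

We give $\g z^s$ the weight $s+1$ and write $C^j_s$, $H^j_s$ for cochains and cohomology of weight $s$. The differential preserves the weight, and the bracket lowers it by one. We have $C^j_s=0$ for $s<j$ and $C^j_j=\Lambda^j\g$. For $a\in\g$, the element $d(az)\in\Lambda^2\g$ is, up to sign, the form $(\xi,\eta)\mapsto(a,[\xi,\eta])$. Consequently
\begin{equation}\label{hjj}
H^j_j=\Lambda^j\g\,\big/\,\big(d(\g z)\wedge\Lambda^{j-2}\g\big).
\end{equation}
The tensors by which we divide in (\ref{hjj}) define zero polyvector fields, because of the Euler identity (\ref{eul2}). The following lemma says that in degrees $2$ and $3$ there are no other relations.

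{\bf Lemma 3.} Let $X$ be one of the spaces (\ref{list}), and let $j=2$ or $3$. Then $H^j_s=0$ for $s\ne j$, and $r\mapsto\pi_r$ induces an isomorphism $H^j_j\to H^0(X,\Lambda^jT_X)$.

{\bf Proof.} We use the theorem of Garland and Lepowsky \cite{GL}. Consider the sets $\Phi$ of positive affine roots which are inversion sets of elements of the affine Weyl group and contain no root of $\g$. The theorem says that $H^j$ is dual to a direct sum of irreducible $\g$-modules, one for each such $\Phi$ with $|\Phi|=j$. If $\Phi=\{m_1\delta-\beta_1,\dots,m_j\delta-\beta_j\}$, the corresponding module has highest weight $\sum\beta_i$ and occurs in weight $s=\sum m_i$.

If a sum of two positive affine roots lies in $\Phi$, then one of the summands does. Also, $\Phi$ contains neither imaginary roots nor roots of $\g$. It follows that every $\beta_i$ is positive. It also follows that $m\delta-\beta\in\Phi$ implies $m'\delta-\beta'\in\Phi$ for all $1\le m'\le m$ and all roots $\beta'\ge\beta$.

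Suppose that some $m_i\ge2$. Then $\Phi$ contains $2\delta-\theta$ and $\delta-\theta$. There are $h^\vee-2\ge2$ disjoint pairs of positive roots $\{\beta,\beta'\}$ with $\beta+\beta'=\theta$. For each of them $\Phi$ contains $\delta-\beta$ or $\delta-\beta'$. Hence $|\Phi|\ge4$.

So for $j\le3$ all $m_i$ equal $1$, which gives the first assertion. By Lemma 2 the roots $\beta_1,\dots,\beta_j$ are then the roots of a $\b$-stable subspace $\m\subset\u$, and $\m$ determines $\Phi$. By Lemma 1 we get $\dim H^j_j\le\dim H^0(X,\Lambda^jT_X)$. The map in question is surjective, so it is bijective. $\square$

{\bf Remark 1.} The relation between the low degree homology of $\n$ and abelian ideals of $\b$ is due to Kostant \cite{Kos2}.

Applying Lemma 3 to $[r,r]\in C^3_3$, we obtain the form of the Jacobi identity that we need.

{\bf Lemma 4.} Let $X$ be one of the spaces (\ref{list}) and $r\in\Lambda^2\g$. The field $\pi_r$ is Poisson if and only if there exists $t_3\in C^2_3\cong\g\otimes\g$ such that
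\begin{equation}\label{jac}
dt_3+\tfrac12[r,r]=0 .
\end{equation}

The components of $t_3$ play the role of the auxiliary constants in \cite{OS}.

\section{Classification of Poisson structures}

\subsection{Recollection of classical $r$-matrices}

The classical Yang--Baxter equation for a $\g\otimes\g$-valued function $\rho(z_1,z_2)$ is
\begin{equation}\label{cybe}
[\rho^{12},\rho^{13}]+[\rho^{12},\rho^{23}]+[\rho^{13},\rho^{23}]=0,
\end{equation}
where $\rho^{ij}$ stands for $\rho(z_i,z_j)$ placed in the tensor factors $i$ and $j$. Let $\mu:\g\otimes\g\to\g$ be the Lie bracket.

{\bf Definition 1.} A normalized $r$-matrix is a meromorphic germ
$$r(u)=\frac{\Omega}{u}+r_0+r_1u+\cdots$$
such that $r(z_1-z_2)$ satisfies (\ref{cybe}), $r^{21}(-u)=-r(u)$, and $\mu(r_0)=0$.

Belavin and Drinfeld \cite{BD1} proved that such a germ extends meromorphically to $\C$, and that its poles form a discrete subgroup $\Gamma\subset\C$. There are three possibilities. In the last two, equivalence means a transformation $\rho\mapsto(\varphi(z_1)\otimes\varphi(z_2))\rho$, where $\varphi$ is a holomorphic germ with values in $\operatorname{Aut}\g$.

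\begin{itemize}
\item If $\Gamma$ has rank $2$, then $r$ is elliptic and $\g=sl_n$. For an oriented basis $\gamma_1,\gamma_2$ of $\Gamma$ we have $r(u+\gamma_i)=(\Ad A_i\otimes1)r(u)$, where $A_1A_2=\varepsilon A_2A_1$ and $\varepsilon$ is a primitive $n$-th root of unity. These data determine $r$, and all such data occur.
\item If $\Gamma$ has rank $1$, then $r$ is equivalent to a trigonometric solution. These solutions are listed in \cite{BD1} in terms of admissible triples on affine Dynkin diagrams and a continuous parameter.
\item If $\Gamma=0$, then $r$ is equivalent to a rational solution. See \cite{St} for their description in terms of orders in the loop algebra.
\end{itemize}

{\bf Definition 2.} A formal $r$-matrix is a solution of (\ref{cybe}) of the form
$$\rho(z_1,z_2)=\frac{\Omega}{z_1-z_2}+t(z_1,z_2),\qquad t\in C^2 .$$
Two formal $r$-matrices are called gauge equivalent if they are related by $\varphi(z_1)\otimes\varphi(z_2)$ for some $\varphi\in\exp(z\g[[z]])$.

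We recall a standard dictionary \cite{Dr,AMSZ}. Pairing with the second tensor factor turns $t\in C^2$ into a skew map $t:\n\to\g[[z]]$. Its graph
$$W=\{\xi+t(\xi):\ \xi\in\n\}$$
satisfies $W^\perp=W$ and $\g((z))=W\oplus\g[[z]]$. The following three conditions are equivalent: $\rho$ satisfies (\ref{cybe}); $W$ is a Lie subalgebra; and
\begin{equation}\label{mc}
\Psi(t):=dt+\tfrac12[t,t]=0 .
\end{equation}
The sign of $d$ is fixed by this convention. An infinitesimal gauge transformation $a\in z\g[[z]]$ changes $t$ by $\pm(da+[t,a])$.

We write $t=t_2+t_3+\cdots$ with $t_s\in C^2_s$. In particular, $t_2=t(0,0)\in\Lambda^2\g$.

\subsection{The classification theorem}

{\bf Theorem 1.} Let $X$ be one of the spaces (\ref{list}). The map $r(u)\mapsto\pi_{r_0}$ is a bijection from the set of normalized $r$-matrices for $\g$ onto the set of holomorphic Poisson structures on $X$.

{\bf Remark 2.} Thus every Poisson structure on $X$ is elliptic, trigonometric or rational, and elliptic structures exist only on $Gr(k,n)$. The first two types are given by explicit lists. The rational type includes all skew-symmetric constant solutions of (\ref{cybe}), and we do not attempt to enumerate these.

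{\bf Remark 3.} For fixed $n$, the same tensors $r$ in (\ref{br}) define Poisson structures on all $Gr(k,n)$ with $3\le k\le n-3$.

\subsection{Proof of the theorem}

{\bf Lemma 5.} The map $\rho\mapsto\pi_{t_2}$ induces a bijection between gauge classes of formal $r$-matrices and Poisson structures on $X$.

{\bf Proof.} The component of weight $s$ in (\ref{mc}) is
\begin{equation}\label{mcs}
dt_s+\tfrac12\sum_{a+b=s+1}[t_a,t_b]=0,\qquad s\ge3 .
\end{equation}
The sum involves only $t_2,\dots,t_{s-1}$. For $s=3$ this is (\ref{jac}), so $\pi_{t_2}$ is Poisson. A gauge transformation changes $t_2$ by an element of $d(\g z)$, so the map is well defined.

Let $\pi$ be a Poisson structure. By Lemmas 1 and 4 we can choose $t_2$ with $\pi=\pi_{t_2}$ and solve (\ref{mcs}) for $s=3$. Let $s\ge4$, and suppose that $t'=t_2+\dots+t_{s-1}$ satisfies (\ref{mcs}) in all weights less than $s$. In any differential graded Lie algebra we have
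$$d\Psi(t')+[t',\Psi(t')]=0 .$$
Since $\Psi(t')$ begins in weight $s$, the second term begins in weight $s+1$. Hence the weight $s$ component of $\Psi(t')$ is closed. It is exact because $H^3_s=0$, so (\ref{mcs}) can be solved for $t_s$. This proves surjectivity.

Let $t$ and $\tilde t$ be two solutions of (\ref{mc}) that give the same $\pi$. Suppose that they agree in weights less than $s$, where $s\ge2$. Then $t_s-\tilde t_s$ is exact. For $s=2$ this follows from the isomorphism in Lemma 3. For $s\ge3$ the difference is closed by (\ref{mcs}), and $H^2_s=0$. So a gauge transformation $\exp(az^{s-1})$ with suitable $a\in\g$ makes $t$ and $\tilde t$ agree in weight $s$ and does not change lower weights. The product of these transformations converges $z$-adically. This proves injectivity. $\square$

Define a symmetric bilinear operation on $\g\otimes\g$ by
$$B(a\otimes b,\,a'\otimes b')=[a,a']\otimes[b,b'].$$
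The computation in the next proof is that of Belavin and Drinfeld \cite{BD2}.

{\bf Lemma 6.} Each gauge class contains exactly one formal $r$-matrix with $\mu(t(z,z))=0$. It has the form $r(z_1-z_2)$, where $r(u)$ is a formal Laurent series satisfying
\begin{equation}\label{ode}
r'=B(r,r).
\end{equation}

{\bf Proof.} Put $h(z)=\mu(t(z,z))$. We have
$$(\varphi(z_1)\otimes\varphi(z_2))\Omega=\Omega+(z_1-z_2)[\varphi'\varphi^{-1}\otimes1,\Omega]+O\big((z_1-z_2)^2\big),$$
and $\mu[b\otimes1,\Omega]=b$. So a gauge transformation replaces $h$ by $\Ad_\varphi h+\varphi'\varphi^{-1}$. The equation $\varphi'=-\varphi h$ has exactly one formal solution with $\varphi(0)=1$. This proves the first assertion.

Now assume that $h=0$, and let $z_3\to z_2$ in (\ref{cybe}). By the invariance of $\Omega$ we obtain
$$[\rho^{12},\rho^{13}]+[\rho^{12}+\rho^{13},\,t^{23}(z_2,z_2)]-[\partial_{z_2}\rho^{13},\Omega^{23}]=0,$$
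where every $\rho$ is evaluated at $(z_1,z_2)$. Apply $\mu$ to the last two tensor factors. The middle term gives $[\rho,1\otimes h(z_2)]=0$. Since $\mu[1\otimes b,\Omega]=-b$, the result is
$$\partial_{z_2}\rho=-B(\rho,\rho).$$
Skew-symmetry of $\rho$ then gives $\partial_{z_1}\rho=B(\rho,\rho)$. Hence $\rho$ depends only on $z_1-z_2$ and satisfies (\ref{ode}). $\square$

{\bf Lemma 7.} The series $r(u)$ of Lemma 6 converges for small $u\neq0$.

{\bf Proof.} In terms of coefficients, (\ref{ode}) reads
$$i\,r_i-2B(\Omega,r_i)=\sum_{a+b=i-1}B(r_a,r_b).$$
Fix a norm on $\g\otimes\g$. There are constants $i_0\geq1$ and $C$, depending only on $\g$, such that
$$|r_i|\le\frac{C}{i}\sum_{a+b=i-1}|r_a||r_b|\qquad\text{for } i\ge i_0 .$$
Let $M=\max_{i<i_0}|r_i|$ and $R=\max(1,CM)$. Induction on $i$ gives $|r_i|\le MR^i$. $\square$

By Lemmas 6 and 7, each gauge class contains exactly one normalized $r$-matrix, and for it $t_2=r_0$. Together with Lemma 5 this proves Theorem 1. $\square$

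{\bf Remark 4.} Let $\mathcal P\subset H^0(X,\Lambda^2T_X)$ be the affine variety of Poisson structures. In the proof of Lemma 5 we may choose $t_2$ by a linear section and solve (\ref{mcs}) by a fixed linear right inverse of $d$. This shows that all $r_i$ are polynomial functions on $\mathcal P$. The estimate in Lemma 7 is therefore locally uniform on $\mathcal P$.

\subsection{Examples}

{\bf Example 1.} Suppose that $r\in\Lambda^2\g$ and that $[r,r]$ is $\g$-invariant. For a suitable $\kappa\in\C$ the function $r+\kappa\,\Omega\coth(\kappa u)$ satisfies (\ref{cybe}); for $\kappa=0$ it is understood as $r+\Omega/u$. It is normalized by the gauge transformation $\varphi=\exp(-z\mu(r))$, which does not move the poles. So the structures of \cite{KRR} are trigonometric or rational. By Theorem 1, no elliptic structure has this form.

{\bf Example 2.} Let $\g=sl_n$ and $\Gamma=\Z+\tau\Z$, and let $A_1,A_2$ be as in Section 3.1. For $(a,b)\in(\Z/n\Z)^2\setminus\{0\}$ choose a nonzero matrix $T_{a,b}$ on which $\Ad A_1$ and $\Ad A_2$ act by $e^{2\pi ia/n}$ and $e^{2\pi ib/n}$. Let $\vartheta$ be the odd Jacobi theta function and put $v_{a,b}=(a\tau-b)/n$. Then
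$$r(u)=\frac1{2n^2}\sum_{(a,b)\ne0}e^{2\pi iau/n}\,\frac{\vartheta'(0)\vartheta(u+v_{a,b})}{\vartheta(u)\vartheta(v_{a,b})}\;T_{a,b}\otimes T_{a,b}^{-1}.$$
The corresponding Poisson structure is proportional to (\ref{br}) with
$$r=\sum_{(a,b)\ne0}\Big(\frac{\vartheta'(v_{a,b})}{\vartheta(v_{a,b})}+\frac{2\pi ia}{n}\Big)T_{a,b}\otimes T_{a,b}^{-1}.$$
Up to scaling and the action of $SL_n$, these are all the elliptic structures.

{\bf Proposition.} Let $X=Gr(k,n)$ with $3\le k\le n-3$. For each primitive $n$-th root of unity $\varepsilon$, the elliptic structures with this value of $\varepsilon$ form a dense subset of an irreducible component of $\mathcal P$. These components are pairwise distinct and have dimension $n^2+1$.

{\bf Proof.} We first show that the elliptic structures form an open subset of $\mathcal P$ in the classical topology. Let $r$ be elliptic. By Remark 4, nearby $r$-matrices are uniformly close to $r$ on a small circle around $0$. By (\ref{ode}) they remain close to $r$ along any fixed path that avoids $\Gamma$, and in particular on small circles around $\gamma_1$ and $\gamma_2$. By the maximum principle they have poles inside both circles, so they are elliptic.

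Let $\mathcal P'$ be a component of $\mathcal P$ that contains an elliptic structure. Put $F(u)=(r(u),r(u))/\dim\g$, using the Killing form on both factors. For elliptic $r$ the function $F$ is even and $\Gamma$-periodic, with principal part $u^{-2}$, so $F=\wp_\Gamma+c$. The constants $c,g_2,g_3$ are multiples of Laurent coefficients of $F$, and hence extend to polynomial functions on $\mathcal P$. The Weierstrass equation for $F-c$ holds on a nonempty open subset of $\mathcal P'$, and therefore on all of $\mathcal P'$. It follows that the elliptic part of $\mathcal P'$ is the connected set $g_2^3\ne27g_3^2$.

On this set $\Gamma$ and the residues $(\Ad A_i\otimes1)\Omega$ vary continuously, so $\varepsilon$ is constant. On the other hand, the elliptic structures with a given $\varepsilon$ form the image of the connected manifold $PGL_n\times\{(\gamma_1,\gamma_2)\}$ under a holomorphic map with countable fibres. This image is irreducible and contains the elliptic part of $\mathcal P'$, so its closure is $\mathcal P'$. The dimension is $(n^2-1)+2$. $\square$

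\section{Degeneracy loci}

\subsection{Recollection of Poisson subvarieties}

Let $\pi$ be a Poisson structure on $X$. We write $F_x\subset T_xX$ for the tangent space to the symplectic leaf through $x$, and we put
$$D_{2l}=\{x\in X:\ \dim F_x\le2l\}.$$
A closed subvariety is called Poisson if it is a union of symplectic leaves. The loci $D_{2l}$, the zero sets of Poisson ideals and the Zariski closures of leaves are Poisson. So are the irreducible components and the singular locus of any Poisson subvariety; see \cite{Pol1,Pym}.

{\bf Theorem 2.} Let $\pi$ be any Poisson structure on one of the spaces (\ref{list}), and let $0\le2l<\dim X$. Then $D_{2l}$ has a component of dimension at least $2l+1$.

\subsection{Zariski closures of symplectic leaves}

The leaves of $\pi$ need not be algebraic. We use Theorem 1 to show that their Zariski closures are filled out by symmetries of $\pi$. The description of leaves by orbits of a Lagrangian subalgebra is familiar from the theory of Poisson homogeneous spaces; see, for example, \cite{EL}.

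Let $r(u)$ be the normalized $r$-matrix of $\pi$, and let $W\subset\g((z))$ be the corresponding subalgebra. Put $W_j=W\cap z^{-j}\g[[z]]$; these spaces are finite-dimensional. The space $W_1$ consists of the elements
$$w_\xi=\xi z^{-1}+r_0(\xi)+O(z),\qquad\xi\in\g,$$
where $r_0$ is regarded as a linear map $\g\to\g$. By the definition of $\pi$, the space $F_x$ is the image of $r_0(\u_x)$ in $\g/\p_x$.

For $x\in X$ put
$$L_x=z^{-1}\u_x+\p_x+z\g[[z]].$$
Choose a grading $\g=\g_{-1}\oplus\g_0\oplus\g_1$ with $\g_1=\u_x$ and $\g_0\oplus\g_1=\p_x$. Then $L_x$ is the image of $\g[[z]]$ under the automorphism of $\g((z))$ that acts on $\g_i((z))$ by $z^{-i}$. Hence $L_x$ is a subalgebra, $L_x^\perp=L_x$, and $L_x$ is its own normalizer.

{\bf Definition 3.} We write $x\sim y$ if there is a $\C((z))$-linear automorphism $\varphi$ of the Lie algebra $\g((z))$ such that $\varphi(W)=W$ and $\varphi(L_x)=L_y$.

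Any $\C((z))$-linear automorphism preserves $\langle\,,\rangle$. Since $W^\perp=W$ and $L_x^\perp=L_x$, it is enough to require inclusions in this definition.

{\bf Lemma 8.} If $x$ and $y$ lie on the same symplectic leaf, then $x\sim y$.

{\bf Proof.} The relation $\sim$ is transitive. So it suffices to consider a holomorphic integral curve $y(s)$ of a local Hamiltonian vector field, defined on a disc, with $y(0)=x$. Its velocity is the class of $r_0(\xi(s))$ for some holomorphic $\xi(s)\in\u_{y(s)}$.

Let $g(s)\in G$ solve $\dot g=r_0(\xi)g$, $g(0)=1$. Then $y(s)=g(s)x$. Since $w_{\xi(s)}-r_0(\xi(s))\in L_{y(s)}$, the element
$$b(s)=\Ad_{g(s)}^{-1}\big(w_{\xi(s)}-r_0(\xi(s))\big)$$
lies in $L_x$. Solve the linear equation $\dot\psi=(\ad b)\psi$, $\psi(0)=1$, modulo successive powers of $z$. This gives automorphisms $\psi(s)$ of the $\C[[z]]$-algebra $L_x$ whose coefficients are holomorphic in $s$.

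The automorphism $\varphi(s)=\Ad_{g(s)}\psi(s)$ maps $L_x$ to $L_{y(s)}$ and satisfies $\dot\varphi=(\ad w_{\xi(s)})\varphi$. Let $v,v'\in W$. As $W$ is a subalgebra, all derivatives of $\varphi(s)v$ at $s=0$ lie in $W$. Hence the holomorphic function $\langle\varphi(s)v,v'\rangle$ vanishes identically, and $\varphi(s)W\subset W^\perp=W$. $\square$

Let $\a\subset\g$ be the subalgebra of elements whose vector fields preserve $\pi$. We denote by $\a(y)$ its image in $T_yX$.

{\bf Lemma 9.} Let $Z$ be the Zariski closure of a symplectic leaf. Then $T_yZ\subset F_y+\a(y)$ for a general point $y\in Z$.

{\bf Proof.} Fix a point $x$ of the leaf. Let $\mathcal R$ be the set of pairs $(y,\varphi)$, where $y\in Z$ and $\varphi$ is as in Definition 3. We claim that $\mathcal R$ is an algebraic variety.

We have $z\g[[z]]\subset L_y\subset z^{-1}\g[[z]]$ for every $y$, so $\varphi(W_1)\subset W_3$. A basis of $W_1$ is a basis of $\g((z))$ over $\C((z))$. Therefore any linear map $W_1\to W_3$ extends uniquely to a $\C((z))$-linear endomorphism $\varphi$ of $\g((z))$, and each Laurent coefficient of $\varphi$ depends linearly on the given map. The conditions that $\varphi$ be a homomorphism, that $\varphi(W)\subset W$ and that $\varphi(L_x)\subset L_y$ are thus Zariski closed. A nonzero homomorphism is an automorphism, because $\g((z))$ is simple over $\C((z))$. So $\mathcal R$ is locally closed in $Z\times\operatorname{Hom}(W_1,W_3)$.

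By Lemma 8 the projection $\mathcal R\to Z$ is dominant. By generic smoothness, every tangent vector $\dot y$ at a general point $y\in Z$ lifts to the velocity of a holomorphic curve $(y(s),\varphi(s))$ in $\mathcal R$. The derivation $\dot\varphi\varphi^{-1}$ at $s=0$ is inner. Write it as $\ad b$ with $b\in\g((z))$. Then $[b,W]\subset W$.

Let $c\in\g$ represent $\dot y$. Differentiating $\varphi(s)L_x=L_{y(s)}$ shows that $b-c$ normalizes $L_y$, so $b-c\in L_y$. Write
$$b=w+a,\qquad w\in W,\quad a=a_0+a_1z+\cdots\in\g[[z]].$$
The polar part of $w$ lies in $z^{-1}\u_y$, so $w=w_\xi$ with $\xi\in\u_y$. Comparing constant terms, we get
$$c\equiv r_0(\xi)+a_0\pmod{\p_y}.$$

It remains to show that $a_0\in\a$. The element $a=b-w$ normalizes $W$, so $[a,w_\eta]=w_{[a_0,\eta]}$ for all $\eta\in\g$. The constant term of this equality is
$$[a_0,r_0(\eta)]-r_0([a_0,\eta])=-[a_1,\eta].$$
Thus the derivative of $r_0$ along $a_0$ lies in $d(\g z)$. By the Euler identity it defines the zero bivector field. $\square$

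\subsection{Proof of the theorem}

Suppose that $\dim D_{2l}\le2l$; this includes the case of empty $D_{2l}$. Then $X\ne D_{2l}$. Among the irreducible Poisson subvarieties not contained in $D_{2l}$ choose one, $Z$, of minimal dimension, and put $Z^\circ=Z\setminus D_{2l}$.

No proper Poisson subvariety of $Z$ meets $Z^\circ$. Hence $Z^\circ$ is smooth, $\pi$ has constant rank $2m\ge2l+2$ on it, and every leaf in $Z^\circ$ is Zariski dense in $Z$. Write $\dim Z=2m+q$. We have
\begin{equation}\label{small}
\dim(Z\setminus Z^\circ)\le2m-2 .
\end{equation}

{\bf Lemma 10.} The canonical bundle of $Z^\circ$ is trivial.

{\bf Proof.} Let $I$ be the ideal sheaf of $Z$ and let $a\in\a$. The identity $\{f,a(g)\}=a\{f,g\}-\{a(f),g\}$ shows that $I+a(I)$ is a Poisson ideal. Its zeros in $Z^\circ$ are the points where $a$ is tangent to $Z$. By the minimality of $Z$, if $a$ is tangent to $Z$ at one point of $Z^\circ$, then it is tangent to $Z$ everywhere.

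By Lemma 9 we can therefore find $a_1,\dots,a_q\in\a$, tangent to $Z$, whose values at some point $y\in Z^\circ$ span a complement of $F_y$ in $T_yZ$. Then
$$v=\pi^m\wedge a_1\wedge\dots\wedge a_q$$
is a nonzero section of the anticanonical bundle of $Z^\circ$. The commutator of $a_i$ with a Hamiltonian vector field is Hamiltonian, so its wedge product with $\pi^m$ vanishes on $Z^\circ$. Hence $v$ is invariant under Hamiltonian flows, and its zero set is a union of leaves. By minimality this set is empty. $\square$

The remaining argument is a variant of the cohomological constraints on invariant subvarieties used in \cite{EK,DPPT}.

Embed $X$ equivariantly in the projectivization of a $G$-module $V$. Choose general linear forms $s_1,\dots,s_{2m-1}$ on $V$ and put
$$Y=Z\cap\{s_1=\dots=s_{2m-1}=0\}.$$
By (\ref{small}) and Bertini's theorem, $Y$ is a smooth projective variety of dimension $q+1$ contained in $Z^\circ$. By Lemma 10 and adjunction, $K_Y\cong\mathcal O_Y(2m-1)$.

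The contraction of $\pi^m$ with $ds_1\wedge\dots\wedge ds_{2m-1}$ is tangent to $Z$ and is annihilated by each $ds_i$. So it defines a section
$$\zeta\in H^0\big(Y,T_Y(2m-1)\big)=H^0\big(Y,T_Y\otimes K_Y\big)=H^0(Y,\Omega^q_Y).$$
The section $\zeta$ is nonzero at the points where the linear space $\{s_i=0\}$ is transverse to the symplectic leaf. Such points exist for general $s_i$. Thus $\zeta\ne0$.

The tensor $r_0$ also defines a quadratic bivector field $\Pi$ on $V$, which lifts $\pi$. We do not need the Jacobi identity for $\Pi$. Let $\hat\zeta$ be the contraction of $\Pi^m$ with $ds_1\wedge\dots\wedge ds_{2m-1}$. On the cone over $Y$ the forms $ds_i$ annihilate the Euler vector field, so $\hat\zeta$ is a homogeneous lift of $\zeta$.

Let $x_j$ be linear coordinates on $V$. Then $f_j=\hat\zeta(x_j)/x_j$ is a section of $\mathcal O_Y(2m-1)$ over the open set $x_j\ne0$, and
$$f_i-f_j=\big\langle\zeta,\ d\log(x_i/x_j)\big\rangle .$$
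The cocycle $d\log(x_i/x_j)$ represents a nonzero multiple of the hyperplane class $H\in H^1(Y,\Omega^1_Y)$. Under the isomorphism $T_Y\otimes K_Y\cong\Omega^q_Y$, pairing with a $1$-form becomes the wedge product. We conclude that
$$H\wedge\zeta=0\quad\text{in }H^1(Y,\Omega_Y^{q+1}).$$
But $\dim Y=q+1$, so by the hard Lefschetz theorem multiplication by $H$ is injective on $H^0(Y,\Omega^q_Y)$. This contradicts $\zeta\ne0$ and proves Theorem 2. $\square$

\section{Conclusion and outlook}

On the spaces (\ref{list}), the Jacobi identity modulo the Euler identity, which is a finite system of quadratic equations, is equivalent to the full classical Yang--Baxter equation with a spectral parameter. This gives both the classification of Poisson structures and Bondal's bounds for their degeneracy loci.

For projective spaces, quadrics and $Gr(2,n)$, Lemma 3 fails in general: the trivector fields detect only a part of $H^3_3$. Normalized $r$-matrices still define Poisson structures on these varieties, and the proof of Theorem 2 applies to them without change. We make no claim about the other Poisson structures there. For projective spaces of large dimension both the classification and Bondal's conjecture remain open.

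We have identified the elliptic irreducible components of $\mathcal P$. To list the other components, one has to decide which trigonometric and rational families are degenerations of larger ones. By Theorem 1 this is a question about $r$-matrices alone, and it no longer involves $X$.

\end{document}
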